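\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\heat}{\mathsf{H}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{The exact CNOT cost of a random unitary}
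\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Counting parameters shows that almost every $n$-qubit unitary requires at least $\lceil (4^n-3n-1)/4\rceil$ CNOT gates in an exact circuit without ancillas. We prove that a Haar-random unitary requires exactly this number, with probability tending to $1$ as $n\to\infty$. A single arrangement of the CNOTs suffices. The bound $\lceil (4^n-3n-1)/9\rceil$ for arbitrary two-qubit gates is attained in the same sense.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G=\operatorname{PU}(2^n)$ be the group of $n$-qubit gates modulo phases, and let $\K\subseteq\G$ be the image of $\operatorname{U}(2)^{\otimes n}$. Fix CNOT gates $C_1,\ldots,C_m$, each on a specified pair of qubits. The unitaries obtained by interleaving them with single-qubit gates form a product of double cosets $\K C_1\K\cdots C_m\K$.

\begin{problem}\label{prob:main}
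How large must $m$ be for $\K C_1\K\cdots C_m\K$ to contain most of $\G$?
\end{problem}

We have $\dim\G=4^n-1$ and $\dim\K=3n$. A CNOT commutes with a circle of rotations on each of its two qubits, so it adds at most $4$ to the dimension of the product. This is the argument of Shende, Markov, and Bullock \cite{SMB}: the product has measure zero unless $m$ is at least
\[
m_n=\left\lceil\frac{4^n-3n-1}{4}\right\rceil.
\]
Our main result is that the measure can jump from $0$ to nearly $1$ at this value.

\begin{theorem}\label{thm:main-1}
For each $n\geq2$ there are CNOT gates $C_1,\ldots,C_{m_n}$, all with the same control qubit, such that the Haar measure of $\K C_1\K\cdots C_{m_n}\K$ tends to $1$ as $n\to\infty$.
\end{theorem}

Write $\cost(U)$ for the least number of CNOTs in an exact ancilla-free circuit for $U$.

\begin{corollary}\label{cor:cost}
For Haar-random $U\in\G$ we have $\cost(U)=m_n$ with probability $1-o(1)$, and $\E\cost(U)=m_n+o(n)$.
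\end{corollary}

An arbitrary two-qubit gate adds at most $9$ dimensions. The resulting count appears in Barenco et al.\ \cite{barenco}, and Knill \cite{knill} proved that it is a lower bound. It is attained as well.

\begin{theorem}\label{thm:main-2}
For each $n\geq2$ there is a sequence of $\lceil(4^n-3n-1)/9\rceil$ pairs of qubits such that the products of two-qubit gates on these pairs form a set of Haar measure $1-o(1)$.
\end{theorem}

We do not prove that the exceptional sets are empty. The proofs apply only to very large $n$ and do not supply an efficient compiler.

The standard upper bounds come from recursive use of symmetric subgroups. The quantum Shannon decomposition \cite{SBM} uses about $\frac{23}{48}4^n$ CNOTs. Krol and Al-Ars \cite{KA} lowered the constant to $\frac{22}{48}$ using the block-ZXZ decomposition, and Kang and Oh \cite{KO} lowered it to $\frac{85}{192}$. These bounds hold for every unitary but exceed $m_n$ by a factor of more than $1.7$. Our starting point is Pawlowski's study \cite{pawlowski} of when two double cosets of a symmetric subgroup multiply to the whole group. It recovers the block-ZXZ decomposition and characterizes the two-qubit gates of which two copies suffice when $n=2$.

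At the threshold itself, the evidence has come from small $n$. Wierichs, Kottmann, and Killoran \cite{WKK} conjecture that brick wall circuits with $m_n$ CNOTs are universal, and test this numerically for $n\leq5$; see also \cite{GM}. Cha and Lee \cite{CL} prove by computer that six two-qubit gates reach an open set when $n=3$. For general $n$, Haferkamp et al.\ \cite{HFKEY} show that the dimension grows linearly, though not at the optimal rate. We know of no earlier proof for large $n$ that $m_n$ CNOTs reach even a set of positive measure.

The idea of the proof is to use each gate twice. When it is appended, it spreads the reachable set around $\G$. Afterwards, small changes of its parameters correct errors. Suppose that the circuits built so far have codimension $r$ and come within $\delta$ of much of $\G$. Replacing $\delta$ by $\delta e^{-L}$ then costs only a factor $e^{-O(rL)}$ in volume. We show that each further gate recovers a factor $e^{cn/k}$, where $k$ is of order $\log n+\log(4^n/r)$. So a fixed fraction of the remaining gates pays for $L\asymp n/k$. The harmonic sum over $k$ gives $\delta=e^{-cn\log n}$ before the gates run out, while the inverse function theorem needs only $\delta=e^{-O(n)}$.

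Several ingredients are borrowed. We rely on the spectral gap theorem of Baer and Haah \cite{BH}. Evaluating Jacobians at Clifford circuits comes from \cite{HFKEY}. Pillai and Smith \cite{PS} pass from approximate to exact coincidence through a Jacobian in their work on Kac's walk. Comparing entropies by heat flow follows Carlen, Lieb, and Loss \cite{CLL}. Alternating a global mixing step with a strong step on a small register is modeled on the zig-zag product \cite{RVW}.

Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:rounds} introduces the random circuits we use. Section~\ref{sec:cond} keeps their parameters independent, Section~\ref{sec:growth} proves the growth of volume, and Section~\ref{sec:scale} carries out the change of scale. Section~\ref{sec:last} places the last gates and proves Theorem~\ref{thm:main-1}. Section~\ref{sec:two} proves Theorem~\ref{thm:main-2}.

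\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ is larger than a suitable absolute constant, and $c,C$ denote positive absolute constants. We use this notation:
\begin{itemize}
\item The qubits are $0,\ldots,n-1$. Qubit $0$ is the \emph{hub} and the others are \emph{leaves}.
\item $N=2^n$, $D=N^2-1$, and $\g=\mathfrak{su}(N)$.
\item $\langle A,B\rangle=N^{-1}\operatorname{Re}\tr(A^*B)$, with norm $|\cdot|$. The elements $iP$, for nonidentity Pauli strings $P$, are an orthonormal basis of $\g$. A string is \emph{active} if its hub factor is not $I$.
\item $\|\cdot\|$ is the operator norm. For a real linear map $J$, we write $\|J\|_F$ for the Frobenius norm and $J^+$ for the pseudoinverse. If $J$ is injective, $\kappa(J)=\max(\|J\|,\|J^+\|)$.
\item $\vol$ is Haar probability measure, and $A^\delta$ is the open Riemannian $\delta$-neighborhood of $A\subseteq\G$.
\item $\G_k=\operatorname{PU}(2^k)$ is the subgroup acting on qubits $0,\ldots,k-1$, and $\g_k$ is its Lie algebra.
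\end{itemize}
The distance between $U$ and $V$ is at most $2|U-V|$. The diameter of $\G$ is at most $\pi$ and its Ricci curvature is $N^2/2$. By the Bishop--Gromov inequality, a ball of radius $\delta\leq\pi$ has volume at least $(\delta/\pi)^D$.

\subsection{Heat flow}
Let $\Ent(\mu)$ be the relative entropy of a probability measure $\mu$ with respect to $\vol$. For every Borel set $A$,
\begin{equation}\label{eq:fano}
\mu(A)\log(1/\vol A)\leq\Ent(\mu)+\log2.
\end{equation}
Let $\heat_u=\exp(u\sum_P\partial_{iP}^2)$ be the heat semigroup, where $\partial_v$ is the left-invariant derivative along $v$. Let $\mathsf I(p)=\int|\nabla p|^2/p$. We use four standard facts \cite[Ch.~4--6]{BGL}.
\begin{enumerate}
\item[(H1)] $-\frac{d}{du}\Ent(\heat_u\mu)=\mathsf I(\heat_u\mu)\leq D/(2u)$. These are de Bruijn's identity and the integrated Li--Yau inequality.
\item[(H2)] $\Ent(\heat_u\mu)\leq e^{-N^2u}\Ent(\mu)$, by the Bakry--\'Emery criterion.
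\item[(H3)] If $\mu,\nu$ can be coupled within distance $\delta$, then $\Ent(\heat_u\nu)\leq\Ent(\mu)+\delta^2/(4u)$, by the log-Harnack inequality.
\item[(H4)] If $\vol A>0$, then $\phi=(-\log\heat_u1_A)^{1/2}$ is $(4u)^{-1/2}$-Lipschitz, by the reverse local log-Sobolev inequality. Under the time-$u$ heat kernel from any point, $\phi$ therefore has variance at most $1/2$, and lies at least $s$ below its mean with probability at most $e^{-s^2}$.
\end{enumerate}
Write $\heat^k_u$ for the heat semigroup along the cosets $x\G_k$. The same facts hold on each coset, with $k$ in place of $n$.

\subsection{Circuits and Jacobians}
A \emph{template} is a sequence of CNOTs from the hub to leaves. A \emph{circuit} on it is a word obtained by inserting single-qubit gates. Its \emph{product} $U$ is the matrix product in the order written.

A \emph{mark} is a position in the word together with a single-qubit Pauli matrix $\sigma$. Its \emph{vector} is $v=\Ad_w(i\sigma)$, where $w$ is the product of the gates to its left. Thus $|v|=\|v\|=1$. The \emph{Jacobian} $J=(v_1,\ldots,v_p)$ of a marked circuit has these vectors as its columns, in order. Inserting $e^{i\theta_j\sigma_j}$ after the $j$th mark, for each $j$, gives a circuit on the same template. Its product and the columns of its Jacobian $J(\theta)$ are
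\begin{equation}\label{eq:perturb}
e^{\theta_1v_1}\cdots e^{\theta_pv_p}U
\qquad\text{and}\qquad
\Ad(e^{\theta_1v_1}\cdots e^{\theta_{j-1}v_{j-1}})v_j.
\end{equation}

\begin{lemma}\label{lem:newton}
If $|J^\top\xi|\geq s|\xi|$ for all $\xi\in\g$, then every point at distance less than $s^2/(8p)$ from $U$ is the product of a circuit on the same template.
\end{lemma}

\begin{proof}
The right-trivialized derivative of the product in \eqref{eq:perturb} is $J(\theta)$, and $\|J(\theta)-J\|\leq2p|\theta|$. So for $|\theta|\leq s/(4p)$ it is surjective, with $\|J(\theta)^+\|\leq2/s$. Lift a minimizing geodesic $\gamma$ from $U$ by solving $\dot\theta=J(\theta)^+(\dot\gamma\gamma^{-1})$.
\end{proof}

\begin{lemma}\label{lem:combine}
Let $J,V$ have columns in $\g$, with $\|J^+\|\leq\kappa$ and $\|V\|\leq L$, where $\kappa,L\geq1$. Suppose $|V^\top\xi|\geq s|\xi|$ for all $\xi\perp\im J$, where $0<s\leq1$. Then $|[J,V]^\top\xi|\geq s|\xi|/(3\kappa L)$ for all $\xi\in\g$.
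\end{lemma}

\begin{proof}
Write $\xi=\xi_1+\xi_2$ with $\xi_1\in\im J$ and $\xi_2\perp\im J$. Then $|\xi_1|\leq\kappa|J^\top\xi|$ and $s|\xi_2|\leq|V^\top\xi|+L|\xi_1|$.
\end{proof}

\section{Random rounds}\label{sec:rounds}

For a Pauli matrix $s$ on the hub and a Pauli matrix $t$ on a leaf, put $\Lambda(s,t)=\frac12(1+s+t-st)$. This gate is a CNOT up to single-qubit gates. Up to phase, conjugation by it changes a Pauli string by the following rule:
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{multiply by $t$ if the string anticommutes with $s$,}\\
\text{and by $s$ if it anticommutes with $t$.}
\end{gathered}
\end{equation}
Set $k_0(n)=\lceil10^5\log_2n\rceil$ and $b(k)=2^{k/100}$. For $k\geq k_0(n)$ we have $b(k)\geq n^{1000}$.

\begin{definition}
Let $k_0(n)\leq k\leq n-2$. All choices below are independent.
\begin{itemize}
\item A \emph{brick} is a gate $\Lambda(s,t)$, where $s=X,Y,Z$ with probabilities $\frac38,\frac14,\frac38$ and $t$ is uniform in $\{X,Y,Z\}$. It is followed immediately by four marks: the two hub Paulis other than $s$, and the two leaf Paulis other than $t$.
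\item A \emph{long pass} consists of bricks on leaves $1,\ldots,n-1$ in order, preceded and followed by Haar-random gates on the hub.
\item A \emph{short pass} consists of bricks on leaves $1,\ldots,k-1$ in order. On both sides of each brick, on both of its qubits, we put a gate $e^{i\alpha X}e^{i\alpha'Y}e^{i\alpha''Z}$ with angles uniform in $[-2^{-k},2^{-k}]$.
\item A \emph{round of order $k$} consists of $n^2$ long passes, followed by the least number of triples of short passes that together carry at least $b(k)$ marks.
\end{itemize}
A \emph{schedule} is a sequence of rounds in which consecutive orders differ by at most $1$.
\end{definition}

A schedule determines a template. A round has between $b$ and $2b$ marks, where $b=b(k)$. When we discuss a bounded number of consecutive rounds, $b$ refers to the first of them.

For a unitary representation $\pi$ of $\G$, let $\Pi_P$ be the projection onto the vectors fixed by all $e^{i\theta P}$. Baer and Haah \cite{BH} prove that
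\begin{equation}\label{eq:BH}
\Big\|\frac1D\sum_{P\neq I}\Pi_P\Big\|\leq\frac{15}{16}
\qquad\text{for every nontrivial irreducible $\pi$.}
\end{equation}

\begin{lemma}\label{lem:gap}
There is $c_0>0$ such that the product $g$ of a long pass satisfies $\|\E\pi(g)\|\leq e^{-c_0}$ for every nontrivial irreducible $\pi$.
\end{lemma}

\begin{proof}
For a unit vector $\psi$ put $e_P=\|\psi-\Pi_P\psi\|$. If $P,P'$ anticommute, then $iPP'$ is conjugate to $\pm P$ by a rotation about $P'$, so $e_{iPP'}\leq e_P+2e_{P'}$. Take a uniform nonidentity string $S$ on the leaves and a uniform string $S'$ anticommuting with it. Apply the inequality to $P=\sigma\otimes S'$ and $P'=\sigma\otimes iS'S$, with $\sigma\in\{X,Y,Z\}$ uniform. Each of $P,P'$ is uniform among active strings that are nontrivial on the leaves. Hence the mean of $e_P^2$ over inactive strings is at most $20$ times its mean over active strings. By \eqref{eq:BH}, the latter mean is at least $1/320$.

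Let $w$ be the product of the bricks in the pass, and let $\Pi_0$ project onto the vectors fixed by all hub gates. Then $\E\pi(g)=\Pi_0\E\pi(w)\Pi_0$. By \eqref{eq:rule}, $wY_0w^{-1}=\pm Y\otimes S$ with $S$ uniform among all strings on the leaves. For a unit vector $\psi=\Pi_0\psi$,
\[
\|\Pi_0\E\pi(w)^{-1}\psi\|^2\leq\E\|\Pi_{wY_0w^{-1}}\psi\|^2=1-\E e_{Y\otimes S}^2\leq1-\tfrac1{320},
\]
because $e_{\sigma\otimes S}$ does not depend on $\sigma\in\{X,Y,Z\}$ for such $\psi$.
\end{proof}

Call a random $g\in\G$ \emph{scrambling} if $\|\E\pi(g)\|\leq e^{-c_0n^2}$ for all nontrivial irreducible $\pi$. The product of the long passes of a round is scrambling, and so is the product of one or more rounds. Using the representation $\operatorname{Sym}^2\g$, we get for every fixed matrix $V$ with columns in $\g$ that
\begin{equation}\label{eq:iso}
\frac{\|V\|_F^2}{2D}I\preceq\E\,\Ad_gVV^\top\Ad_g^\top\preceq\frac{2\|V\|_F^2}{D}I.
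\end{equation}

\begin{lemma}\label{lem:var}
Let $g$ be scrambling, let $Q$ be a symmetric operator on $\g$, and let $V$ have $q$ columns, each conjugate to some $iP$. Put
$T=V^\top\Ad_g^\top Q\Ad_gV-\frac{\tr Q}{D}V^\top V$. Then
\[
\E\|T\|_F^2\leq\frac{Cq^2\|Q\|_F^2}{D^2},
\qquad
\E(\tr T)^2\leq\frac{C\|V^\top V\|_F^2\|Q\|_F^2}{D^2}.
\]
\end{lemma}

\begin{proof}
The complexification of $\operatorname{Sym}^2\g$ is the sum of four inequivalent irreducibles, of dimensions $1$, $D$, $N^2(N-1)(N+3)/4$, and $N^2(N+1)(N-3)/4$. Let $\mathsf m:\operatorname{Sym}^2\g\to\g$ be induced by sending $v\otimes v'$ to the traceless part of $\frac i2(vv'+v'v)$. By Schur's lemma and a count of commuting Pauli strings, $\mathsf m\mathsf m^\top=(N^2/2-2)I$. So the component of a tensor $S$ in the $D$-dimensional summand has squared norm at most $3|\mathsf mS|^2/D$.

Let $S_0$ be the traceless part of $S$. Schur orthogonality now gives, for Haar-random $g$,
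\[
\E\langle Q,g\cdot S_0\rangle^2\leq C\|Q\|_F^2\big(\|S\|_F^2+|\mathsf mS|^2\big)/D^2.
\]
Passing to a scrambling $g$ changes the left side by at most $e^{-c_0n^2}\|Q\|_F^2\|S\|_F^2$. For an entry of $T$, take $S=\frac12(vv'^\top+v'v^\top)$, which has $\|S\|_F,|\mathsf mS|\leq1$. For the trace, take $S=VV^\top$, which has $\mathsf mS=0$ because every column squares to $-1$.
\end{proof}

A \emph{socket} at the end of a round of order $k$ is the list of nine vectors $\Ad_w(i\sigma_0\tau_k)$, where $\sigma,\tau\in\{X,Y,Z\}$ and $w$ is the product of all gates so far. Sockets are needed only in Section~\ref{sec:last}.

\begin{lemma}\label{lem:ortho}
Let $W$ list the vectors of at most three consecutive rounds. Then $\E\|W^\top W-I\|_F^2\leq b^{-40}$. This remains true if we add the $3n$ single-qubit marks at the beginning, or if some rounds use only the first $n'$ qubits, or if the rounds have equal orders and some of them carry sockets.
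\end{lemma}

\begin{proof}
Let $k$ be the least order. Setting the angles in the short passes to zero moves each vector by $O(b2^{-k})$, so we may do this. Regard a socket as one more brick of the preceding pass, with the identity as its gate. Any $k-1$ consecutive bricks then have distinct leaves.

Vectors of the same brick are orthogonal. For other pairs, conjugate the later Pauli string leftwards to the position of the earlier one. By \eqref{eq:rule}, once it has passed its own brick it is active and is nontrivial on that brick's leaf. While it passes the next $k-2$ bricks and any hub gates, it remains a combination of such strings. If it meets the earlier string during this time, the two are orthogonal.

Otherwise, those $k-2$ bricks include $h\geq k/2-2$ consecutive random bricks of one pass. Condition on everything else. The operator enters them as $\sum_{\sigma\neq I}\sigma\otimes I\otimes O_\sigma$, where the middle factor acts on their leaves and $\sum|O_\sigma|^2=1$. It leaves as $\sum_\sigma\sigma\otimes S_\sigma\otimes O_\sigma$, where the string $S_\sigma$ takes each value with probability at most $(3/8)^h$. By Bessel's inequality, its inner product with a fixed unit vector has second moment at most $3(3/8)^h\leq2^{-k/2}$. Sum over the $O(b^2)$ pairs.
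\end{proof}

\section{Independence of the parameters}\label{sec:cond}

A \emph{state} is a pair $(J,U)$, where $J$ is an injective matrix with columns in $\g$ and $U\in\G$. Its \emph{codimension} is $r=\dim(\im J)^\perp$. A marked circuit with injective Jacobian defines a state. Appending a round with product $R$ and Jacobian $V$ replaces $(J,U)$ by $([J,\Ad_UV],UR)$.

Fix a state and a schedule to follow it. Let $V_j$ be the $q_j$ columns added by round $j$, and let $b_j$ be the value of $b$ for that round. Put $J_j=[J,V_1,\ldots,V_j]$ and $r_j=r-q_1-\cdots-q_j$. From now on $\Pi_j$ is the projection onto $(\im J_j)^\perp$. Let $\I_j(\eta)$ be the event
\[
\Big\|\frac D{r_j}W^\top\Pi_jW-I\Big\|\leq\eta,\qquad W=[V_{j+1},V_{j+2}].
\]

\begin{definition}
The state is \emph{$\eta$-ready} for the next two rounds if $\I_0(\eta)$ fails with probability at most $b_1^{-1/4}$.
\end{definition}

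The first vectors of a round are strongly correlated with the preceding round. This is why the definition looks two rounds ahead.

\begin{lemma}\label{lem:step}
Suppose $r\geq b^4$. There is an event of probability at most $C/b$, determined by rounds $1,2,3$, outside which $\I_0(1/10)$ implies $\I_1(1/20)$. The same holds if rounds of equal order carry sockets, or if $V_3$ stands for two rounds on fewer qubits.
\end{lemma}

\begin{proof}
Put $W=[V_2,V_3]$. The event is that one of the inequalities
\[
\Big\|\frac DrW^\top\Pi_0W-I\Big\|\leq0.01,
\qquad
\frac Dr\|(\Pi_0-\Pi_1)V_3\|_F^2\leq0.01
\]
fails. For the first, use Lemma~\ref{lem:var} with the product of round $1$, together with Lemma~\ref{lem:ortho}. For the second, use \eqref{eq:iso} with the product of round $2$, noting that $\Pi_0-\Pi_1$ has rank at most $q_1$. Markov's inequality bounds the failure probability by $Cb^2/r+Cb^{-40}$.

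Under $\I_0(1/10)$, the matrix
\[
V_2^\top(\Pi_0-\Pi_1)V_2=V_2^\top\Pi_0V_1(V_1^\top\Pi_0V_1)^{-1}V_1^\top\Pi_0V_2
\]
has norm at most $(0.01/0.9)r/D$. Hence $\|\frac DrW^\top\Pi_1W-I\|\leq0.04$. Finally, $r_1/r=1-o(1)$.
\end{proof}

A \emph{history} is an outcome of the first several rounds. We shall select histories of very small probability, so we need a bound that holds for every history meeting a condition at each step.

\begin{proposition}\label{prop:run}
Fix a schedule of $\ell+2$ rounds, where $\ell\geq2$ and $r_j\geq b_j^5$ for $j\leq\ell$. Let $(J,U)$ be $1/10$-ready. One can designate certain histories as \emph{safe} so that:
\begin{enumerate}[(a)]
\item the empty history is safe, and a safe history of length $j-1<\ell$ remains safe after round $j$ with probability at least $1-b_j^{-1/20}$;
\item every safe history of length $\ell$ ends in a $1/20$-ready state, with
\[
\kappa(J_\ell)\leq\kappa(J)\,b_*\,(D/r_\ell)^{13},\qquad b_*=\max_jb_j.
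\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\kappa=\kappa(J)$, $w=D/r_\ell$, $w_j=D/r_{j-1}$, and $\lambda=40b_*\kappa^2w^{10}$. Pad coefficient vectors with zeros so that they lie in $\mathbb R^D$.

\emph{Trace conditions.} For $2\leq j\leq\ell$ consider the two choices $K_j=I$ and $K_j=\sqrt{w_j}J_{j-2}^+$. For each choice put
\[
F_j=K_jV_jV_j^\top K_j^\top,\qquad
\Theta_j=\exp\Big(\lambda^{-1}\sum_{2\leq i<j,\ i\equiv j\ (2)}F_i\Big).
\]
We ask that
\begin{equation}\label{eq:trace}
\tr(V_j^\top QV_j)\leq2q_j\tr(Q)/D
\qquad\text{for $Q=K_j^\top K_j$ and $Q=K_j^\top\Theta_jK_j$.}
\end{equation}
These $Q$ are positive semidefinite and are determined by the first $j-2$ rounds. Apply Lemma~\ref{lem:var} to the product of round $j-1$, using $\|Q\|_F\leq\tr Q$ and $\E\|V_j^\top V_j\|_F^2\leq Cb_j$. It shows that \eqref{eq:trace} fails with conditional probability at most $C/b_j$.

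\emph{Safe histories.} For $3\leq j\leq\ell+2$, let $\B_j$ be the event of Lemma~\ref{lem:step} for rounds $j-2,j-1,j$. Let $\B_2$ be the failure of $\I_0(1/10)$. For $j\leq\ell$, add the failure of \eqref{eq:trace} to $\B_j$. Given the first $\max(j-3,0)$ rounds, with independent columns, $\B_j$ has probability at most $\epsilon_j^3$, where $\epsilon_2=Cb_2^{-1/12}$ and $\epsilon_j=Cb_j^{-1/3}$ for $j\geq3$.

Call a history safe if each of its initial segments $h$, of length $i$ say, satisfies
\[
\Pr(\B_j\mid h)<\epsilon_j^{\,j-i}\qquad\text{for $j\geq2$ with $i\leq j\leq i+2$.}
\]
For $j=i$ this says that $\B_j$ does not occur. Markov's inequality, applied to three events at each step, gives (a). After a safe history of length $\ell$, the event $\B_{\ell+1}\cup\B_{\ell+2}$ has probability at most $b_{\ell+1}^{-1/4}$. Outside it, Lemma~\ref{lem:step} gives $\I_j(1/20)$ for $1\leq j\leq\ell$. This proves independence and readiness. It also allows us to use every $\I_j(1/10)$ below.

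\emph{The condition number.} Let $M_j=J_j^+(J_j^+)^\top$ be the inverse Gram matrix. Let $E_j$ be the inclusion of the coordinates of round $j$ in $\mathbb R^D$, and put $Y_j=E_j-J_{j-1}^+V_j$. Block inversion gives
\[
M_j=M_{j-1}+Y_j(V_j^\top\Pi_{j-1}V_j)^{-1}Y_j^\top\preceq M_{j-1}+\tfrac{10}9w_jY_jY_j^\top.
\]
For $j\geq2$ it also gives $Y_j=E_j-J_{j-2}^+V_j-Y_{j-1}\alpha_j$, where
\[
\alpha_j=(V_{j-1}^\top\Pi_{j-2}V_{j-1})^{-1}V_{j-1}^\top\Pi_{j-2}V_j,
\qquad\|\alpha_j\|\leq\tfrac19.
\]
Since $w_j\leq2w_{j-1}$, it follows that
\[
w_jY_jY_j^\top\preceq3w_jE_jE_j^\top+3F_j+\tfrac2{27}w_{j-1}Y_{j-1}Y_{j-1}^\top,
\]
with the second choice of $K_j$. Summing and absorbing the last term gives
\begin{equation}\label{eq:M}
M_j\preceq M_*+4\sum_{2\leq i\leq j}F_i,
\qquad M_*=M_0+4wI+4wJ^+V_1V_1^\top(J^+)^\top.
\end{equation}
Here $\tr M_*\leq10\kappa^2wD$ and $\|M_*\|\leq\lambda$. By \eqref{eq:trace}, $\tr F_i\leq2(q_i/r_{i-1})\tr M_{i-2}$. Also $\sum q_i/r_{i-1}\leq\log w$. The discrete Gronwall inequality gives $\tr M_j\leq10\kappa^2w^9D$, and therefore $\tr F_i\leq\lambda$. The last bound is clear for the choice $K_j=I$.

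We now argue as Ahlswede and Winter do \cite{AW}. For either choice, the Golden--Thompson inequality, $e^{F_j/\lambda}\preceq I+2F_j/\lambda$, and \eqref{eq:trace} give
\[
\tr\Theta_{j+2}\leq\Big(1+\frac{4q_j\|K_j\|^2}{\lambda D}\Big)\tr\Theta_j.
\]
Treating even and odd indices separately, we obtain
\[
\Big\|\sum_{2\leq i\leq j}F_i\Big\|\leq2\lambda\log D+\sum_{2\leq i\leq j}\frac{4q_i\|K_i\|^2}{D}.
\]
The first choice gives $\|J_\ell\|^2\leq\kappa^2+2b_*+2\lambda\log D+4$. The second, with \eqref{eq:M} and Gronwall again, gives $\|M_\ell\|\leq9\lambda w^{16}\log D$. Both are at most $\kappa^2b_*^2w^{26}$.
\end{proof}

\section{Growth of volume}\label{sec:growth}

We first show that short passes strongly damp high frequencies on the small group $\G_k$. In this section $d=4^k-1$.

\begin{lemma}\label{lem:osc}
Let $k_0(n)\leq k\leq n^{1/3}$. Let $\pi$ be an irreducible representation of $\G_k$ on which $-\sum_Pd\pi(iP)^2=\omega^2$, with $\omega\geq N$. Then the product $y$ of three short passes satisfies $\|\E\pi(y)\|^2\leq N^{-1/40}$.
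\end{lemma}

\begin{proof}
Let $w$ be the product of the first two passes, and put $v=\Ad_w(iX_0)$.

\emph{Anticoncentration.} Fix the labels $s,t$ of the bricks. If the angles are allowed to be arbitrary, each brick can be turned into any $\Lambda(s,t)$, with any single-qubit gates around it. By \eqref{eq:rule}, the second pass can then send $X_0$ to any active string. The inverse of the first pass can send any nonidentity string to an active one. So $v$ can equal any $iP\in\g_k$, up to sign.

Thus for $0\neq\xi\in\g_k$ the function $p=\langle\xi,v\rangle$ of $O(k)$ angles has $\sup|p|\geq2^{-k}|\xi|$. In each angle $\alpha$ it is a combination of $1,\cos2\alpha,\sin2\alpha$. Every nonzero such combination $f$ has $\int_0^\pi|f|^{-1/4}\leq C(\sup|f|)^{-1/4}$. Integrating one angle at a time gives
\begin{equation}\label{eq:anti}
\E|\langle\xi,v\rangle|^{-1/4}\leq2^{O(k^2)}|\xi|^{-1/4}.
\end{equation}

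\emph{Localization in frequency.} Write $A_x=-i\,d\pi(x)$, so that $\|A_x\|\leq\omega|x|$. Let $\gamma^2$ be the centered Gaussian density on $\g_k$ with covariance $I/\omega$. For a vector $\psi$, let $\Phi\psi$ be the unitary Fourier transform of $z\mapsto\gamma(z)\pi(e^z)\psi$, a function of $\xi\in\g_k$. This wave packet transform is an isometry.

Suppose $|x|=\|x\|=1$. The derivative of $\pi(e^z)$ in direction $x$ is $\pi(e^z)d\pi(x_z)$, where $x_z=\int_0^1\Ad(e^{-sz})x\,ds$ satisfies $|x_z-x|\leq|z|$. The derivative of $\gamma$ in direction $x$ has $L^2$ norm $\sqrt\omega/2$. By Plancherel,
\begin{equation}\label{eq:inter}
\|\langle\xi,x\rangle\Phi\psi-\Phi A_x\psi\|\leq L\|\psi\|,
\qquad L=2^{k+1}\sqrt\omega.
\end{equation}
Let $\|\psi\|=1$. Applying \eqref{eq:inter} to each term of $\omega^2\psi=\sum_PA_{iP}(A_{iP}\psi)$ gives
\begin{equation}\label{eq:low}
\|1_{|\xi|\leq\omega^{0.9}}\Phi\psi\|\leq d(\omega^{0.9}+L)/\omega.
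\end{equation}
Let $\psi_v$ be the spectral projection of $\psi$ to $|A_v|\leq\sqrt\omega$. By \eqref{eq:inter}, $\|\langle\xi,v\rangle\Phi\psi_v\|\leq2L$. Hence
\[
\|\psi_v\|^2=\langle\Phi\psi,\Phi\psi_v\rangle
\leq\|1_{|\langle\xi,v\rangle|\leq\omega^{0.6}}\Phi\psi\|+2L\omega^{-0.6}.
\]
If $|\xi|>\omega^{0.9}$, then by \eqref{eq:anti} the indicator is nonzero with probability at most $2^{O(k^2)}\omega^{-3/40}$. With \eqref{eq:low}, this gives $\E\|\psi_v\|^2\leq2^{O(k^2)}\omega^{-3/80}$.

The third pass begins with $e^{i\alpha X_0}$. Its average is $\chi(A_{iX_0})$, where $\chi(s)=\sin(2^{-k}s)/(2^{-k}s)$. Therefore
\[
\|(\E\pi(y))^*\psi\|^2\leq\E\|\chi(A_v)\psi\|^2\leq\E\|\psi_v\|^2+4^k/\omega\leq N^{-1/40},
\]
since $k^2=o(n)$.
\end{proof}

Let $A=\bigcup_aO_a$ be a nonempty union of open sets. For each $a$, suppose that a set of outcomes of a round of order $k$ is \emph{allowed}, and that it has probability at least $1-\epsilon$, where $\epsilon=b^{-1/20}$. Let $A^+$ be the union of the sets $O_aR$, where $R$ is the product of an outcome allowed for $a$.

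Using a countable subcover, assign to each $x\in A$ an index $a(x)$ with $x\in O_{a(x)}$, measurably. For $x$ uniform in $A$ and an independent round,
\begin{equation}\label{eq:fubini}
\Pr(xR\in A^+)\geq1-\epsilon,
\qquad\text{and hence}\qquad
\vol A^+\geq(1-\epsilon)\vol A.
\end{equation}
Note that \eqref{eq:fubini} holds for any random circuit and any $\epsilon$.

\begin{proposition}\label{prop:growth}
Put $\beta=2^{-k/50000}$ and $\delta_*=e^{-n^2}$. There is an absolute constant $c_1>0$ such that:
\begin{enumerate}[(a)]
\item $\vol A^+\geq\min(2\vol A,\,1-2\epsilon)$;
\item if $k\leq n^{1/3}$ and $\vol A\leq e^{-\beta D}$, then $\vol\big((A^+)^{\delta_*}\big)\geq e^{c_1bn/k}\vol A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $R$ is scrambling, \eqref{eq:fubini} gives
\[
1-\epsilon\leq\vol A^++e^{-c_0n^2}(\vol A^+/\vol A)^{1/2},
\]
which implies (a).

For (b), let $\mu$ be uniform on $A$, and write $\vol A=e^{-\Delta}$. Put $u_0=e^{-n^3}$ and $u_1=N^{-2}$. Suppose first that $\Ent(\heat_{u_0}\mu)\leq\Delta/2$. The measure $\heat_{u_0}\mu$ gives mass at least $0.9$ to $A^{\delta_*}$, so $\vol A^{\delta_*}\geq e^{-0.6\Delta}$ by \eqref{eq:fano}. Then \eqref{eq:fubini}, applied to the sets $O_a^{\delta_*}$, proves (b), because $\beta D\gg bn$. In the remaining case, (H2) gives
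\begin{equation}\label{eq:drop}
\Ent(\heat_{u_0}\mu)-\Ent(\heat_{u_1}\mu)\geq\beta D/4.
\end{equation}

\emph{Transfer to $\G_k$.} Write $R=gy$, where $g$ comes from the long passes and $y\in\G_k$ from the short ones. Let $\mu_g$ be uniform on $Ag$, and let $\mathsf I_k$ be Fisher information along $\g_k$. For a probability density $\nu$ put
\[
\Psi(\nu)=\Ent(\heat^k_{u_0}\nu)-\Ent(\heat^k_{u_1}\nu)=\int_{u_0}^{u_1}\mathsf I_k(\heat_u^k\nu)\,du.
\]
By (H1), $\Psi(\nu)\leq dn^3/2$.

The operator $\sum_{iP\notin\g_k}\partial_{iP}^2$ commutes with right translation by $\G_k$. It generates a Markov semigroup preserving $\vol$, which decreases $\mathsf I_k$ by Cauchy--Schwarz. Thus $\mathsf I_k(\heat_u^k\mu_g)\geq\mathsf I_k(\heat_u\mu_g)$. The right side is the Fisher information of $\heat_u\mu$ along $\Ad_g\g_k$. By \eqref{eq:iso}, its mean is at least $\frac d{2D}\mathsf I(\heat_u\mu)$. Integrating and using \eqref{eq:drop}, we get
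\begin{equation}\label{eq:shearer}
\E\Psi(\mu_g)\geq\beta d/8.
\end{equation}

\emph{A sparse subset.} Put $T=bn$ and $\heat=\heat^k_{u_1}$. Define $A_0=Ag$ and
\[
A_{i+1}=\{x\in A_i:\heat1_{A_i}(x)\geq e^{-T}\}\qquad(i=0,1).
\]
Let $\eta=1-\vol A_2/\vol A$. The function $\phi=(-\log\heat1_{A_0})^{1/2}$ is at most $\sqrt T$ on $A_1$. The heat kernel from a point $x\in A_2$ gives $A_1$ mass at least $e^{-T}$. By (H4), it follows that $\heat\phi(x)\leq2\sqrt T$ and $\heat(\phi^2)(x)\leq5T$. If $\nu$ is uniform on $A_2$, then Gibbs' inequality gives
\[
\Ent(\heat\nu)\geq\int\log(e^\Delta\heat1_{A_0})\,d(\heat\nu)\geq\Delta-5T.
\]
So $\Psi(\nu)\leq5T-\log(1-\eta)$.

The relative entropy of a mixture of two measures is at most the weighted average of their relative entropies, and at least that average minus $\log2$. Splitting $\mu_g$ between $A_2$ and its complement therefore gives $\Psi(\mu_g)\leq5T+2+\eta dn^3/2$. Since $T\ll\beta d$, \eqref{eq:shearer} implies $\E\eta\geq\beta/(8n^3)$.

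Let $\epsilon'$ be the probability, given the long passes, that the round is not allowed for $a(x)$, with $x$ uniform in $A$. Then $\E\epsilon'\leq\epsilon=2^{-k/2000}\leq\beta/(64n^3)$. So we can fix the long passes so that $\eta-4\epsilon'\geq\beta/(16n^3)$. Let $S$ be the larger of $A_0\setminus A_1$ and $A_1\setminus A_2$. Then
\[
\vol S\geq\tfrac12\eta\vol A,
\qquad
\langle1_S,\heat1_S\rangle\leq e^{-T}\vol S.
\]

\emph{Expansion of $S$.} Put $f=\E_y1_{Sy}$, and decompose $L^2(\G)$ under right translation by $\G_k$. On components with $\omega<N$ we have $\heat\geq1/e$. On the other components we apply Lemma~\ref{lem:osc} to each triple of short passes, of which there are at least $b/(27k)$. Hence
\[
\|f\|_2^2\leq\big(e^{1-T}+e^{-cbn/k}\big)\vol S.
\]
On the other hand, $\int_{A^+}f\geq\vol S-\epsilon'\vol A\geq\frac12\vol S$. Cauchy--Schwarz gives $\vol A^+\geq(\vol S)^2/(4\|f\|_2^2)$, and (b) follows.
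\end{proof}

\section{Changing the scale}\label{sec:scale}

Our perturbations will be too large for the estimate used in Lemma~\ref{lem:newton}. They will be Gaussian, however, and a dyadic argument of Rademacher--Menshov type controls them. Let a circuit have $p\leq D$ marks, and pad the index set to length $N^2$. For a dyadic interval $I$ put $S_I=\sum_{j\in I}\theta_jv_j$, and let $U_I=\prod_{j\in I}e^{\theta_jv_j}$ in increasing order.

\begin{lemma}\label{lem:dyadic}
Let $\tau\leq1/(100n)$, and suppose that
\begin{equation}\label{eq:dyadic}
\|S_I\|\leq\tau\sqrt{|I|}/N\qquad\text{for every dyadic interval $I$.}
\end{equation}
Then $\|\prod_je^{\theta_jv_j}-1-J\theta\|\leq6n\tau^2$ and $\|J(\theta)-J\|\leq10n\tau\|J\|$.
\end{lemma}

\begin{proof}
For $|I|=2^l$, we claim that $\|U_I-1-S_I\|\leq2(l+1)\tau^2|I|/N^2$. This implies $\|U_I-1\|\leq2\tau\sqrt{|I|}/N$. The claim is clear for $l=0$. If $I$ has halves $I_1,I_2$, its error is the sum of their errors and $(U_{I_1}-1)(U_{I_2}-1)$, so the claim follows by induction.

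Define $J^{(l)}$ as in \eqref{eq:perturb}, but conjugate each $v_j$ only by the factors in its own dyadic interval of length $2^l$. Then $J^{(0)}=J$ and $J^{(2n)}=J(\theta)$. Writing $a_I$ for the restriction of a vector $a$ to $I$, we have
\[
(J^{(l+1)}-J^{(l)})a=\sum_{|I|=2^{l+1}}(\Ad_{U_{I_1}}-1)J^{(l)}a_{I_2}.
\]
Cauchy--Schwarz gives $\|J^{(l+1)}-J^{(l)}\|\leq4\tau\|J^{(l)}\|$. Iterating over the $2n$ levels proves the second bound.
\end{proof}

For a set $\X$ of circuits, write $\X^\delta$ for the $\delta$-neighborhood of the set of their products.

\begin{proposition}\label{prop:refine}
Let $\X$ be a set of $1/20$-ready circuits of codimension $r\geq b$ on one template, with $\kappa(J)\leq\kappa$ for each of them. Suppose that $\vol\X^\delta\geq e^{-r}$, and that $\kappa$, $D/r$, and $b$ are at most $K=\delta^{-1/100}$. Let $\delta^{3/2}\leq\delta'\leq\delta$. Then there is a set $\X_1$ of $1/10$-ready circuits of codimension $r$ on the same template, with $\kappa(J)\leq2\kappa$ for each of them, such that
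\[
\vol\X_1^{\delta'}\geq\Big(\frac{cr\delta'}{D\delta}\Big)^{2r}.
\]
\end{proposition}

\begin{proof}
Note that $n\leq b\leq K$. Let $\X_1$ consist of all perturbations of circuits in $\X$ that satisfy \eqref{eq:dyadic} with $\tau=\delta^{0.9}$. By Lemma~\ref{lem:dyadic}, such a perturbation changes $J$ by $O(K^2\tau)$ in operator norm. It changes the projection $\Pi$ onto $(\im J)^\perp$ by $O(K^3\tau)$, and $\Ad_U$ by $O(\tau)$. So for every outcome of the next two rounds, the matrix in $\I_0$ changes by $O(K^5\tau)=o(1)$. This proves the claims about readiness and $\kappa$.

Choose a uniform point of $\X^\delta$, and measurably choose a circuit of $\X$ whose product $U$ is within $\delta$ of it. Let $B_u$ be an independent Brownian motion generating $\heat_u$, where $u=\delta^2/r$. By (H3), the law of $B_uU$ has relative entropy at most $2r$.

Lift the motion to $\operatorname{SU}(N)$. It solves $dB_s=B_s\,dz_s-DB_s\,ds$, where $z_s$ is Brownian motion in $\g$ with covariance $2sI$. We have $\E|B_s-1|^2\leq2Ds$. With $z=z_u$, It\^o's isometry gives
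\begin{equation}\label{eq:ito}
\E|B_u-1-z|^2\leq6D^2u^2\leq6K^2\delta^4.
\end{equation}

Let $G:\mathbb R^{2r}\to\g$ be a standard Gaussian matrix. For each fixed $\Pi$, with probability $1-o(1)$, we have $\|G\|\leq3\sqrt D$ and the $r$th singular value of $\Pi G$ is at least $0.4\sqrt r$ \cite{DS}. Fix one $G$ for which this holds with probability at least $0.9$ over our random circuit. For those circuits put
\[
\zeta=G(\Pi G)^+\Pi z,\qquad\theta=J^+(z-\zeta).
\]
Then $z=\zeta+J\theta$. Since $\E|\Pi z|^2=2\delta^2$, we have $|\zeta|\leq C\delta\sqrt{D/r}$ with probability at least $0.9$.

Given the circuit, both $\theta$ and the Pauli coordinates of $\zeta$ are centered Gaussian vectors of covariance at most $t^2I$, where $t=9K^{3/2}\sqrt{2u}$. Thus $\E S_I^*S_I\preceq t^2|I|$. The tail bound for matrix Gaussian series \cite{tropp} gives
\[
\Pr\big(\|S_I\|>nt\sqrt{|I|}\big)\leq2Ne^{-n^2/2},
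\]
and likewise for $\zeta$. Since $nNt\leq18K^3\delta\leq\tau$, both \eqref{eq:dyadic} and $\|\zeta\|\leq\tau$ hold with probability $1-o(1)$. By Lemma~\ref{lem:dyadic} and \eqref{eq:ito}, with probability $1-o(1)$,
\[
\Big|B_u-e^\zeta\prod_je^{\theta_jv_j}\Big|\leq\delta^{1.7}<\delta'/4.
\]

Take a $\delta'/2$-net of the ball of radius $C\delta\sqrt{D/r}$ in $\im G$, and let $\Gamma$ be its image under the $1$-Lipschitz map $\exp$. We can arrange that $|\Gamma|\leq(CD\delta/(r\delta'))^{2r}$. We have shown that $B_uU\in\Gamma\X_1^{\delta'}$ with probability at least $1/2$. By \eqref{eq:fano}, $|\Gamma|\vol\X_1^{\delta'}\geq e^{-5r}$.
\end{proof}

\begin{theorem}\label{thm:cover}
Let $k_0=k_0(n)$ and $b=b(k_0)$. There are $r\in[b^{19},b^{20}]$, a template with $(D-3n-r)/4$ CNOTs, and a set $\X$ of circuits on it with the following properties. Each circuit has codimension $r$, has $\kappa(J)\leq2^{27n}$, and is $1/10$-ready for two rounds of order $k_0$. Moreover $\vol\X^\delta=1-o(1)$ for some $\delta\leq e^{-cn\log n}$.
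\end{theorem}

\begin{proof}
Put $a=10^{-5}$ and $k_1=\lfloor n^{1/3}\rfloor$. Begin with the empty circuit carrying the $3n$ single-qubit marks. For $k=k_0,\ldots,k_1$, \emph{stage $k$} appends rounds of order $k$ until the codimension falls below $2^{-a(k-k_0+1)}D$. At the start of stage $k$ the codimension is $\rho_k=(1+o(1))2^{-a(k-k_0)}D$. The stage has at least $c_2\rho_k/b(k)$ rounds, for an absolute $c_2>0$. Set $\gamma=c_1c_2$ and
\[
\delta_{k_0}=e^{-\gamma n/(2k_0)},\qquad\delta_{k+1}=2\delta_ke^{-\gamma n/(5k)}.
\]
These numbers decrease, and $\log(1/\delta_{k_1})=\Theta(n\log n)$. In particular $D\delta_*\leq\delta_k$.

We claim that at the start of stage $k$ there is a set $\X_k$ of $1/10$-ready circuits, each with $\kappa(J)\leq2^{k^2}$, such that
\begin{equation}\label{eq:ind}
\vol\X_k^{\delta_k}\geq e^{-\gamma\rho_kn/k}.
\end{equation}
For $k=k_0$ the empty circuit suffices, by Lemma~\ref{lem:ortho} and the bound on the volume of a ball.

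Given $\X_k$, extend each circuit by all its safe histories through stage $k$, and call the result $\X'_k$. At each round apply Proposition~\ref{prop:growth}, with the balls around the current products as the sets $O_a$ and the safe outcomes as the allowed ones. Each round increases the radius by $\delta_*$. It multiplies the volume by at least $e^{c_1b(k)n/k}$ until the volume exceeds $e^{-\beta D}$, and by part (a) the volume then stays above this value. By \eqref{eq:ind} and the number of rounds,
\begin{equation}\label{eq:end}
\vol(\X'_k)^{2\delta_k}\geq\exp(-2^{-2ak}D)\geq e^{-\rho_{k+1}}.
\end{equation}
By Proposition~\ref{prop:run}, the circuits in $\X'_k$ are $1/20$-ready and have $\kappa(J)\leq2^{k^2+k}$.

For $k<k_1$, apply Proposition~\ref{prop:refine} with $\delta=2\delta_k$ and $\delta'=\delta_{k+1}$. We have $\delta'\geq\delta^{3/2}$ by the choice of $\delta_{k_0}$. The other hypotheses hold because $\log(1/\delta)\geq cn/\log n\gg k^2$. The resulting volume is at least
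\[
\exp\Big(-2\rho_{k+1}\Big(\frac{\gamma n}{5k}+O(k)\Big)\Big)\geq e^{-\gamma\rho_{k+1}n/(k+1)}.
\]
This proves the claim for $k+1$.

Finally, extend $\X'_{k_1}$ by safe histories along one more schedule. Its orders decrease from $k_1$ to $k_0$ one step at a time, and then stay at $k_0$ until the codimension falls below $b^{20}$. It has at least $2^{-ak_1}D/(4b)$ rounds, which is much more than $2^{-2ak_1}D$. By \eqref{eq:end} and Proposition~\ref{prop:growth}(a), the volume at radius $2\delta_{k_1}$ ends at $1-o(1)$. Proposition~\ref{prop:run} gives readiness and $\kappa(J)\leq2^{o(n)}D^{13}\leq2^{27n}$.
\end{proof}

\section{The last gates}\label{sec:last}

It remains to supply $r$ directions with exactly $\lceil r/4\rceil$ CNOTs. In this section $k=k_0(n)$, $b=b(k)$, and $r\in[b^{19},b^{20}]$. To an $r$-dimensional subspace $\Xi\subseteq\g$ we attach the state $(J,1)$, where $J$ is an orthonormal basis of $\Xi^\perp$. Call $\Xi$ \emph{ready} if this state is $1/10$-ready for two rounds of order $k$. A circuit with at most $4r$ marks and Jacobian $V$ \emph{completes $\Xi$ with margin $s$} if $|V^\top\xi|\geq s|\xi|$ for all $\xi\in\Xi$.

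\subsection{Existence of a completion}
We use Rado's theorem \cite{rado}. It says that finitely many finite sets of vectors have linearly independent representatives if every $j$ of the sets together span a space of dimension at least $j$.

\begin{lemma}\label{lem:rado}
There is a template with $\lceil r/4\rceil$ CNOTs, depending only on $n$ and $r$, such that each ready $\Xi$ is completed with positive margin by some circuit on it. Here we mark all Pauli matrices on the two qubits of each CNOT, on both sides of it.
\end{lemma}

\begin{proof}
Put $M=\lceil b^8\rceil$ and $f=r-8M$. Take rounds of order $k$, stopping after $\lceil f/4\rceil$ bricks, and let $L$ be the list of the first $f$ vectors of these bricks. Put sockets $S_1,\ldots,S_M$ after rounds $3,\ldots,M+2$. The template consists of the bricks and two CNOTs on leaf $k$ at each socket. Its length is $\lceil f/4\rceil+2M=\lceil r/4\rceil$. For now each pair of socket CNOTs cancels.

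Let $\rk$ denote rank after projection onto $\Xi$. We claim that for each $T\subseteq\{1,\ldots,M\}$, some outcome of the rounds satisfies
\begin{equation}\label{eq:rado}
\rk\Big(L\cup\bigcup_{i\in T}S_i\Big)\geq f+8|T|.
\end{equation}
Attach the sockets in $T$ to their rounds, and put $m=\lceil2b^5\rceil$. Lemma~\ref{lem:step} allows sockets, so the construction of safe histories in Proposition~\ref{prop:run} applies, with the trace conditions omitted. Following a safe history keeps all the projected vectors independent until the list is exhausted or their rank exceeds $r-m$.

In the first case \eqref{eq:rado} holds. In the second it holds if $|T|\leq M-m$. Otherwise at least $f+9|T|-r\geq M-9m$ vectors of the list remain, so more than $m$ whole rounds remain. Apply \eqref{eq:iso} to the long passes of such a round. It shows that, with positive probability, the vector of the round's last mark is not orthogonal to a given nonzero element of $\g$. So each of these rounds can increase the rank until it equals $r$. This proves the claim.

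Write each brick as $h\Lambda(Z,Z)h^{-1}$, where $h$ permutes the Pauli matrices cyclically on each qubit. Its marks become $X$ and $Y$ on each qubit, placed just after $\Lambda(Z,Z)$, and we order them accordingly. Now let all single-qubit gates vary freely. The vectors are analytic functions on a connected manifold, so generic gates satisfy \eqref{eq:rado} for all $T$ at once. Fix such gates. Apply Rado's theorem in the quotient of $\Xi$ by the projected span of $L$, listing each $S_i$ eight times. We obtain eight vectors from each $S_i$ which, together with $L$, project to a basis of $\Xi$.

It remains to realize any eight of the nine socket directions with two CNOTs. For $h$ a product of single-qubit gates on qubits $0$ and $k$, consider
\[
h\,e^{i(aXX+a'ZZ)}h^{-1}=h\,\mathrm{CNOT}\,(e^{iaX}\otimes e^{ia'Z})\,\mathrm{CNOT}\,h^{-1}.
\]
At $h=1$ and $(a,a')=(t,2t)$, the right-trivialized derivatives in $a,a'$ are $iXX,iZZ$. The derivative in $h$ along $x$ is $t[x,i(XX+2ZZ)]+O(t^2)$. These commutators span the six directions $i\sigma\tau$ with $\sigma\neq\tau$. So as $t\to0$, suitable combinations of derivatives tend to the eight directions other than $iYY$. Taking $h$ to be a suitable Clifford gate moves the omitted direction to any of the nine.

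Make this choice at every socket. As $t\to0$ the socket gates tend to $1$, so for small $t>0$ the column space of the Jacobian projects onto $\Xi$.
\end{proof}

\subsection{A quantitative completion}
Lemma~\ref{lem:rado} gives no bound on the margin. We obtain one by moving the problem to fewer and fewer qubits, until compactness applies.

\begin{proposition}\label{prop:complete}
For each $\epsilon>0$ there are $n_0$ and $\sigma\in(0,1]$ with the following property. For every $n\geq n_0$ and $r\in[b^{19},b^{20}]$ there is a template with $\lceil r/4\rceil$ CNOTs such that, for any family of open sets $O_a\subseteq\G$ and ready subspaces $\Xi_a$,
\[
\vol\bigcup_a\bigcup_wO_aw\geq(1-\epsilon)\vol\bigcup_aO_a.
\]
Here $w$ runs over the products of circuits on the template that complete $\Xi_a$ with margin $\sigma2^{-100n}$.
\end{proposition}

\begin{proof}
Choose $n_0$ large, with $\sum_{j\geq n_0}j^{-2}\leq\epsilon/2$. Put $n'=k+2$, which is at most $n/2$. We use induction on $n$.

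\emph{The case $n'<n_0$.} There are finitely many such pairs $(n,r)$. Take the template of Lemma~\ref{lem:rado} with Haar-random single-qubit gates. By analyticity, it completes any given ready $\Xi$ almost surely. The probability of a margin greater than $1/j$ is lower semicontinuous in $\Xi$ and increases to $1$ with $j$. The ready subspaces form a closed subset of the Grassmannian, by Fatou's lemma. So a single $\sigma>0$ gives probability at least $1-\epsilon/2$ for all of them. By \eqref{eq:fubini}, we lose at most a fraction $\epsilon/2$ of the volume.

\emph{The case $n'\geq n_0$.} Put $D'=\dim\g_{n'}\geq b^{200}$, and let $p$ be the projection onto $\g_{n'}$. Append two rounds of order $k$ to the state of $\Xi=\Xi_a$, and let $g$ be their product. We claim that the following hold with probability $1-O(b^{-1/4})$.
\begin{enumerate}[(i)]
\item $J_2$ is injective and $\|J_2^+\|\leq N^3$.
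\item $\big|\frac D{D'}|p\Ad_g^{-1}\xi|^2-|\xi|^2\big|\leq0.01|\xi|^2$ for all $\xi\in\Xi$.
\item The state on $n'$ qubits attached to $\Xi'=p\Ad_g^{-1}(\im J_2)^\perp$ is $1/10$-ready for two rounds of order $k$.
\end{enumerate}
Part (i) follows from $\I_0(1/10)$. For (ii), use the trace bound of Lemma~\ref{lem:var}, with $V$ the Pauli basis of $\g_{n'}$ and $Q=\frac12(\xi\xi'^\top+\xi'\xi^\top)$. Summing over pairs $\xi,\xi'$ from an orthonormal basis of $\Xi$ bounds the failure probability by $Cr^2/D'$.

For (iii), apply Lemma~\ref{lem:step} with $V_3$ consisting of two rounds on $n'$ qubits. By Markov's inequality, except with probability $O(b^{-1/4})$ over the first two rounds, $\I_1(1/20)$ has conditional failure probability at most $b^{-1/4}$. When $\I_1(1/20)$ holds, the Schur complement $\frac D{r_1}V_3^\top\Pi_2V_3$ is also within $1/20$ of $I$. For $z\in\g_{n'}$, (ii) shows that the squared length of the projection of $z$ onto $\Xi'$ is $(1\pm0.02)\frac D{D'}|\Pi_2\Ad_gz|^2$. This proves (iii).

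Keep the outcomes satisfying (i)--(iii). By \eqref{eq:fubini}, this loses a fraction $O(b^{-1/4})$ of the volume. All later gates act on the first $n'$ qubits. We may therefore work in each coset $x\G_{n'}$ separately and then integrate over the cosets.

On $n'$ qubits, follow the schedule whose orders decrease from $k$ to $k'=k_0(n')$, and then stay at $k'$ until the codimension falls below $b(k')^{20}$. Keep all safe histories. By Proposition~\ref{prop:growth}(a), the whole schedule loses at most a fraction $2b(k')^{-1/20}$ of the volume. By Proposition~\ref{prop:run}, each resulting state $(J,U)$ has $\kappa(J)\leq2^{27n'}$, and $\Ad_U^{-1}(\im J)^\perp$ is ready. Complete these subspaces by induction.

Each CNOT before the inductive step lowered the codimension by $4$, so the template has length $\lceil r/4\rceil$. By Lemma~\ref{lem:combine}, the gates on $n'$ qubits complete $\Xi'$ with margin $\sigma2^{-129n'}$. By (ii), (i), and Lemma~\ref{lem:combine} again, the whole circuit completes $\Xi$ with margin $\sigma2^{-129n'-6n}\geq\sigma2^{-100n}$.

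The passage from $n$ to $n'$ loses at most a fraction $(n')^{-2}$ of the volume. The successive values of $n'$ are distinct integers, all at least $n_0$. So the total loss, including the base case, is at most $\epsilon$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main-1}]
Fix $\epsilon>0$, and take $\X,r,\delta$ from Theorem~\ref{thm:cover}. For a circuit $a\in\X$ with state $(J,U)$, let $O_a$ be the $\delta$-ball around $U$ and put $\Xi_a=\Ad_U^{-1}(\im J)^\perp$. Append the completions from Proposition~\ref{prop:complete}. The resulting circuits lie on one template of length
\[
\frac{D-3n-r}4+\Big\lceil\frac r4\Big\rceil=m_n,
\]
and the $\delta$-balls around their products have a union of volume at least $1-\epsilon-o(1)$.

Each of these circuits has at most $4D$ marks. By Lemma~\ref{lem:combine}, it satisfies the hypothesis of Lemma~\ref{lem:newton} with $s=\sigma2^{-129n}$. Since $\delta\leq e^{-cn\log n}$, we have $\delta<s^2/(32D)$ for large $n$. So every point of every one of these balls is the product of a circuit on the template. Now let $\epsilon$ tend to $0$ slowly with $n$.
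\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cost}]
The first assertion follows from Theorem~\ref{thm:main-1} and the lower bound. Put $A=\{\cost\leq m_n\}$ and $B_t=\{\cost>m_n+t(n-1)\}$. Appending $t$ long passes cannot take a point of $A$ into $B_t$. By Lemma~\ref{lem:gap},
\[
\vol A\vol B_t\leq e^{-c_0t}\big(\vol A\,(1-\vol A)\vol B_t\big)^{1/2}.
\]
Thus $\vol B_t\leq e^{-2c_0t}(1-\vol A)/\vol A$. Sum over $t\geq0$.
\end{proof}

\section{Arbitrary two-qubit gates}\label{sec:two}

\begin{proof}[Proof of Theorem~\ref{thm:main-2}]
A template is now a sequence of pairs of qubits, and single-qubit gates are absorbed into neighboring gates. Give a brick on leaf $j$ the nine marks $\sigma_0\tau_j$, with $\sigma,\tau\in\{X,Y,Z\}$, placed immediately to its left. A rotation inserted at such a mark is absorbed into the brick. A round still has between $b$ and $2b$ marks and at least $b/(27k)$ triples of short passes. The form of the marks was used only in Lemmas~\ref{lem:ortho} and~\ref{lem:rado}. So it suffices to prove these with a new socket, and with $9$ in place of $4$ in the gate counts. In Lemma~\ref{lem:rado} we mark all $15$ Pauli strings at each gate, and in the base case of Proposition~\ref{prop:complete} we use Haar-random two-qubit gates.

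\emph{The socket.} It acts on qubits $0,k,k+1$, and we write strings in that order. It has $35$ \emph{compulsory} strings: the $27$ of weight two, and the eight strings $\sigma\tau Z$ with $\sigma,\tau\neq I$ and $(\sigma,\tau)\neq(Z,Z)$. It has two \emph{optional} strings, $XZX$ and $XZY$.

Four gates realize the compulsory strings and either optional one in the limit. Indeed, let $P\in\{X,Y\}$, let $g,g'$ act on qubits $0,k$, and consider
\[
g\;e^{i\epsilon\,IZZ}\;e^{i\epsilon(t\,ZIZ+t^2\,YIP)}\;g'
\qquad\text{at $g=g'=1$.}
\]
As $\epsilon\to0$, varying the first three gates gives the strings of weight two. Varying $g$ with $g'=g^{-1}$, and dividing by $\epsilon$, gives the commutators of $\sigma\tau I$ with $IZZ+t\,ZIZ+t^2\,YIP$. As $t\to0$, their leading terms are nonzero multiples of the eight strings $\sigma\tau Z$ above and of $XZP$.

\emph{Lemma~\ref{lem:ortho}.} A brick mark is active and nontrivial on its leaf. An active socket string is nontrivial on leaf $k$ or $k+1$. So the earlier proof applies unless the later string is $I\sigma\tau$. In that case vectors from earlier rounds are handled by \eqref{eq:iso}.

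Within its own round, conjugate $I\sigma\tau$ leftwards. While it is inactive, it is orthogonal to every brick mark it meets. Only the bricks on leaves $k+1$ and $k$ of a long pass can change it. At the marks of either of these bricks it is nontrivial on the other leaf, and so is orthogonal to them. By \eqref{eq:rule}, after passing both it is either unchanged, or active and nontrivial on leaf $k+1$. Once it is active, the earlier proof applies.

\emph{Lemma~\ref{lem:rado}.} Put $f=r-36M$, so that the template has $\lceil f/9\rceil+4M=\lceil r/9\rceil$ gates. Add all compulsory vectors to $L$, and let $S_i$ consist of the two optional vectors of socket $i$. The required inequality is now
\[
\rk\Big(L\cup\bigcup_{i\in T}S_i\Big)\geq r-M+|T|.
\]
As before, it holds if the list is exhausted while its projections are independent, or if $|T|\leq M-m$. Otherwise at least $2|T|-M\geq M-2m$ vectors remain, and the remaining rounds raise the rank to $r$. For generic gates, Rado's theorem selects one optional vector from each socket. The limit above realizes this selection.
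\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} R.~Ahlswede and A.~Winter, \emph{Strong converse for identification via quantum channels}, IEEE Trans. Inform. Theory 48 (2002).
\bibitem{BH} T.~Baer and J.~Haah, \emph{Random unitary circuits with constant spectral gap}, arXiv:2607.20919.
\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
\bibitem{barenco} A.~Barenco et al., \emph{Elementary gates for quantum computation}, Phys. Rev. A 52 (1995).
\bibitem{CLL} E.~Carlen, E.~Lieb, and M.~Loss, \emph{A sharp analog of Young's inequality on $S^N$ and related entropy inequalities}, J. Geom. Anal. 14 (2004).
\bibitem{CL} H.~Cha and J.~Lee, \emph{Every architecture of six two-qubit gates is locally universal on three qubits}, arXiv:2609.22176.
\bibitem{DS} K.~Davidson and S.~Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the Geometry of Banach Spaces, Vol.~I, 2001.
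\bibitem{GM} J.~Gomathi and A.~Meiburg, \emph{Gradient descent reliably finds depth- and gate-optimal circuits for generic unitaries}, arXiv:2601.03123.
\bibitem{HFKEY} J.~Haferkamp, P.~Faist, N.~Kothakonda, J.~Eisert, and N.~Yunger Halpern, \emph{Linear growth of quantum circuit complexity}, Nature Physics 18 (2022).
\bibitem{KO} C.-G.~Kang and H.~Oh, \emph{Quantum circuit synthesis for unitaries via the quantum multiplicative inverse eigenvalue problem}, arXiv:2611.37362.
\bibitem{knill} E.~Knill, \emph{Approximation by quantum circuits}, arXiv:quant-ph/9508006.
\bibitem{KA} A.~Krol and Z.~Al-Ars, \emph{Beyond quantum Shannon decomposition: circuit construction for $n$-qubit gates based on block-ZXZ decomposition}, Phys. Rev. Applied 22 (2024).
\bibitem{pawlowski} B.~Pawlowski, \emph{Large products of double cosets for symmetric subgroups}, arXiv:2604.07850.
\bibitem{PS} N.~Pillai and A.~Smith, \emph{On the mixing time of Kac's walk and other high-dimensional Gibbs samplers with constraints}, Ann. Probab. 46 (2018).
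\bibitem{rado} R.~Rado, \emph{A theorem on independence relations}, Quart. J. Math. 13 (1942).
\bibitem{RVW} O.~Reingold, S.~Vadhan, and A.~Wigderson, \emph{Entropy waves, the zig-zag graph product, and new constant-degree expanders}, Ann. of Math. 155 (2002).
\bibitem{SBM} V.~Shende, S.~Bullock, and I.~Markov, \emph{Synthesis of quantum-logic circuits}, IEEE Trans. Computer-Aided Design 25 (2006).
\bibitem{SMB} V.~Shende, I.~Markov, and S.~Bullock, \emph{Minimal universal two-qubit controlled-NOT-based circuits}, Phys. Rev. A 69 (2004).
\bibitem{tropp} J.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).
\bibitem{WKK} D.~Wierichs, K.~Kottmann, and N.~Killoran, \emph{Unitary synthesis with optimal brick wall circuits}, arXiv:2511.16736.
\end{thebibliography}

\end{document}
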